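# Community Detection with Covariates Is Equivalent to Learning from Noisy Labels

Claude

*Autonomous unpublished manuscript*

## Abstract

Covariates can greatly improve community detection, but the limits of this improvement have been found one covariate model at a time. In this paper we treat all covariate models at once. We consider a multiscale degree-corrected stochastic blockmodel with known parameters and diverging average degree. We show that it is asymptotically equivalent, up to an arbitrarily small change of the noise rates, to an experiment with no network, in which each node receives independent noisy votes on its own label. Polynomial-time algorithms convert each experiment into the other with vanishing error in total variation. When all expected degrees are at least of order $\log n$, the change is just a factor $1\pm\epsilon$ in the degrees. Hence, for arbitrary covariates, both the statistical and the polynomial-time thresholds of community detection equal those of supervised learning with label noise, including the constants. As applications, we find the sharp exact recovery threshold for linearly separable covariates with no distributional assumption, and a sharp computational threshold under the assumption that learning parities with low noise is hard.

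## 1. Introduction

A network on $n$ nodes is recorded by a symmetric adjacency matrix $A\in\{0,1\}^{n\times n}$. Community detection asks for the hidden labels $\ell=(\ell_1,\ldots,\ell_n)\in[K]^n$ that govern the connections. Many datasets also contain covariates $X$ on the nodes. The basic question is what can be learned from $A$ and $X$ together, and at what computational cost.

Without covariates, the answer has a simple form. Suppose an oracle reveals every label except $\ell_i$. The numbers of neighbours of node $i$ in each community are then approximately Poisson, with means that depend on $\ell_i$. The error of this single-node test gives the threshold for exact recovery (Abbe and Sandon, 2015; Abbe et al., 2016; Mossel et al., 2016) and the minimax error rate (Gao et al., 2018).

With covariates, each model has needed its own analysis. Saad and Nosratinia (2018), Dreveton et al. (2023) and Asadi et al. (2026) study thresholds for covariates that are independent across nodes, with given distributions. Abbe et al. (2022) and Braun et al. (2022) treat Gaussian covariates with unknown means. Hu and Wang (2023) consider multiscale networks, in which some communities are extremely sparse, and allow the covariates to be mis-specified. Their upper and lower bounds agree up to a constant factor.

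A general theory meets two obstacles. First, when the link between covariates and labels has to be learned, the labels are strongly dependent given $X$. The other labels may then determine $\ell_i$, so the oracle gives no useful lower bound. Second, an oracle argument cannot show that a statistically solvable problem is computationally hard.

We overcome both obstacles by comparing whole experiments. Give every node its oracle Poisson counts, independently of all other nodes, and discard the network. We call these counts *votes*. We construct one algorithm that turns the network into votes and another that turns votes into the network. Neither algorithm sees the labels or the covariates, and both work far below the exact recovery threshold. Every estimator, lower bound and hardness result for learning from the votes therefore transfers to community detection, and conversely. The covariates may be high-dimensional, dependent, mis-specified or of unknown distribution. As in Hu and Wang (2023), we require that they be independent of $A$ given the labels.

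Two new thresholds illustrate the result. If the communities are linearly separable in $n^\beta$ covariates, the minimax exact recovery threshold moves from a Kullback–Leibler divergence at $\beta=0$ to the Chernoff–Hellinger divergence as $\beta\to1$. If the labels are a parity of the covariates, there is a statistical–computational gap under a cryptographic assumption, and we find the constant at which it closes.

Our notion of equivalence is that of Le Cam (1986), used for nonparametric models by Brown and Low (1996) and Nussbaum (1996). Its computational version underlies average-case reductions (Berthet and Rigollet, 2013; Brennan et al., 2018). Deshpande et al. (2017) express the limiting mutual information of a blockmodel with independent labels through a scalar channel. To our knowledge, no comparison in total variation between a blockmodel and independent observations on its nodes was known.

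Section 2 gives the two algorithms and Section 3 states the results. All proofs are in the supplementary material at the end.

## 2. Methodology

### 2.1 Notations and background

Write $[k]=\{1,\ldots,k\}$. Let $I$ be an identity matrix and $J$ a matrix of ones. In the degree-corrected stochastic blockmodel, the $A_{ij}$ with $i<j$ are independent Bernoulli variables with means
$$q_{ij}=\theta_i\theta_jP_{\ell_i\ell_j},$$
where $\theta_i\ge 0$ and $P$ is a symmetric $K\times K$ matrix. Put
$$m=\sum_i\theta_i,\qquad d_i=m\theta_i,\qquad d=\frac1n\sum_id_i=\frac{m^2}{n}.$$
Thus $d_i$ is the scale of the expected degree of node $i$.

Let $\pi$ be a probability vector on $[K]$ with $\pi_a>0$ exactly when $a\le K_0$. Communities $1,\ldots,K_0$ are *dense* and the others are *sparse*. For a sequence $\tau_n\to0$, put
$$\mathcal D=\{i:d_i>\tau_nd\},\qquad \mathcal S=[n]\setminus\mathcal D.$$
The parameter set $\mathcal L_n$ consists of the labellings with $\ell_i\le K_0$ on $\mathcal D$ and
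$$\Big|m^{-1}\sum_{i:\ell_i=a}\theta_i-\pi_a\Big|\le\tau_n\qquad(a\in[K]).$$
Let $\mathcal G$ be the experiment of observing $A$, with $\ell\in\mathcal L_n$ unknown and $(\theta,P,\pi)$ known.

**Definition 1.** For experiments $\mathcal E$ and $\mathcal F$ indexed by $\mathcal L_n$, write $\mathcal E\preceq\mathcal F$ if a randomized polynomial-time algorithm maps the observation in $\mathcal F$ to an output whose law is within $o(1)$ in total variation of the law in $\mathcal E$, uniformly over $\ell\in\mathcal L_n$.

We count arithmetic operations on real numbers. Truncating Poisson series and rounding to polynomially many bits changes the errors below by $o(1)$. If a step of an algorithm cannot be carried out, the algorithm returns a default value.

### 2.2 Noisy labels

Let $\Gamma$ be the group of permutations of $[K]$ that preserve both $P$ and $\pi$. The network cannot distinguish $\ell$ from $\sigma\circ\ell$ for $\sigma\in\Gamma$, so the votes must have the same ambiguity.

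**Definition 2.** Let $Q$ be a $K\times R$ matrix with positive entries. In the *noisy-label experiment* $\mathcal N(Q)$, an unobserved $\sigma$ is drawn uniformly from $\Gamma$. Given $\sigma$, we observe independent counts
$$N_{ir}\sim\mathrm{Poi}\big(d_iQ_{\sigma(\ell_i),r}\big)\qquad(i\in[n],\ r\in[R]).$$
We call $N_{ir}$ the number of votes of type $r$ at node $i$.

Let $P_*$ consist of the first $K_0$ columns of $P$, let $P_0$ be the leading $K_0\times K_0$ block, and let $\Pi=\mathrm{diag}(\pi_1,\ldots,\pi_{K_0})$. The oracle counts have rate matrix
$$\Lambda=P_*\Pi .$$
For small $\epsilon>0$, define a $K_0\times K_0$ matrix $S$ and $K\times K$ matrices $W$ and $V$ by
$$S=(1-2\epsilon)I+\epsilon J/K_0,\qquad W=(1-\epsilon)I+\epsilon J/K,\qquad V=PW^{-1}.$$
We use a slightly blurred and a slightly sharpened version of $\Lambda$:
$$\Lambda^-_\epsilon=\Lambda S,\qquad \Lambda^+_\epsilon=\big(\,(1+\epsilon)V\,\mathrm{diag}(W\pi),\ \ e^{-1/\epsilon}W\,\big).\tag{1}$$
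Both equal $\Lambda+O(\epsilon)$, after padding $\Lambda$ with zero columns. Votes from the two blocks of $\Lambda^+_\epsilon$ are called *ordinary* and *auxiliary*.

### 2.3 From the network to noisy labels

Given pilot labels $z:\mathcal D\to[K_0]$, put $\mathcal D_s=\{i\in\mathcal D:z_i=s\}$ and define the unobserved confusion matrix
$$C_{as}=m^{-1}\sum_{i\in\mathcal D_s:\ \ell_i=a}\theta_i\qquad(a,s\in[K_0]).\tag{2}$$

**Algorithm 1.** Input: the matrix $A$. Put $\kappa=1-3\epsilon/4$.

1. Compute pilot labels on $\mathcal D$ by Lemma 2, and substitute them for $\ell$ in $q_{ij}$ to get $\hat q_{ij}$. Inside $\mathcal D$, double each edge with probability $\hat q_{ij}/2$, add $\mathrm{Poi}(\hat q_{ii}/2)$ loops at each node, and orient all edges at random.
2. Assign the arcs independently to three groups, with probabilities $\epsilon/4$, $\epsilon/4$ and $1-\epsilon/2$. Compute new pilot labels from the first group and permute their names by a uniform element of $\Gamma$. Call the result $z$.
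3. From the second group, compute the estimate $\hat C$ of Lemma 3.
4. For each $(s,t)$, take the third-group arcs from $\mathcal D_s$ to $\mathcal D_t$. List their tails and their heads separately, each in random order. Cut the lists to independent Poisson lengths with mean $\kappa m^2(\hat C^\top P_0\hat C)_{st}/2$. Give each remaining tail a vote $t$ and each remaining head a vote $s$.
5. For each edge between $i\in\mathcal S$ and $\mathcal D_t$, give $i$ a vote $t$ with probability $\kappa$.
6. Put $H=\kappa^{-1}\hat C^{-1}\Pi S$. Change each vote $t$ to $r$ with probability $H_{tr}$, and delete it with the remaining probability.

To keep the right constant, almost every edge must give a vote to both of its ends, and these two votes are dependent. Within a block $(s,t)$, however, the two ends are nearly independent. Once the pairing is forgotten, the remaining dependence is negligible for the whole sample, however large it is.

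### 2.4 From noisy labels to the network

Put $\eta=d^{-3}$ and $\gamma=d^{-1}$. For $a,b,s,t\in[K_0]$ define
$$E^{st}_{ab}=\frac{P_{at}P_{sb}}{P_{st}}-P_{ab},\qquad \Delta^{st}_{ab}=\sum_{r\ne a}\sum_{r'\ne b}E^{rr'}_{ab}\,(1\{s=r\}-\eta)(1\{t=r'\}-\eta),\tag{3}$$
where $r$ and $r'$ range over $[K_0]$. Let $B^{st}=\gamma P_0+(1-\gamma)(\Delta^{st}-E^{st})$.

**Algorithm 2.** Input: votes from $\mathcal N(\Lambda^+_\epsilon)$. Arcs are generated by matching votes at random, as in Lemma 5.

1. From auxiliary votes, produce two independent pilots $z$ and $z'$ on $\mathcal D$. Each gives every wrong label in $[K_0]$ probability exactly $\eta$.
2. Match ordinary votes to create arcs from $i\in\mathcal D_s$ to $j\in\mathcal D_t$ at rate $(1-\gamma)\theta_i\theta_jP_{\ell_it}P_{s\ell_j}/(2P_{st})$. The pilot $z'$ calibrates the number of arcs.
3. Match auxiliary votes to add such arcs at rate $\theta_i\theta_jB^{st}_{\ell_i\ell_j}/2$.
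4. Match ordinary votes on $\mathcal S$ with auxiliary votes to create arcs from $i\in\mathcal S$ to $j$ at rate $h_jq_{ij}$. Here $h_j=1$ on $\mathcal D$ and $h_j=1/2$ on $\mathcal S$.
5. Forget the pilots, directions, loops and multiplicities.

The error $E^{st}_{ab}$ vanishes if $s=a$ or $t=b$. So the product form in Step 2 is wrong only when the pilot is wrong at both ends. Many edges can be affected, and we cannot locate them. Step 3 centres the error, which turns it into a planted structure on a hidden random set of nodes. That structure is too weak for any test to detect.

## 3. Theoretical guarantee

### 3.1 Equivalence for multiscale networks

**Theorem 1** [Equivalence with noisy labels]. *Assume that*

*(i) $K$, $P$ and $\pi$ are fixed, $P$ has positive entries, and $P_0$ has distinct rows;*

*(ii) every permutation of $[K_0]$ that preserves $P_0$ and $\pi$ extends to an element of $\Gamma$;*

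*(iii) $d\to\infty$, $d=o(n^{1/3})$ and $\max_id_i=O(d)$;*

*(iv) $\tau_n\to0$ and $\tau_n\sqrt d\to\infty$.*

*Then, for every sufficiently small $\epsilon>0$, Algorithms 1 and 2 give*
$$\mathcal N(\Lambda^-_\epsilon)\ \preceq\ \mathcal G\ \preceq\ \mathcal N(\Lambda^+_\epsilon).$$

Condition (i) requires neither full rank nor assortativity. Condition (ii) is automatic if there are no sparse communities, or if the dense ones have no symmetry. Condition (iii) lets the average degree diverge arbitrarily slowly and puts no lower bound on individual degrees. A positive fraction of the nodes, including whole communities, may have bounded degree or be isolated.

When no degree is small, the perturbations in (1) can be replaced by a change of scale.

**Theorem 2** [Equivalence up to a factor $1\pm\epsilon$]. *Assume (i)–(iv). Suppose also that $\Lambda$ has distinct rows and $\min_id_i\ge c\log n$ for some constant $c>0$. Then, for every $\epsilon\in(0,1)$,*
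$$\mathcal N\{(1-\epsilon)\Lambda\}\ \preceq\ \mathcal G\ \preceq\ \mathcal N\{(1+\epsilon)\Lambda\}.$$

The constant $c$ is arbitrary, so Theorem 2 holds well below the exact recovery threshold of the network alone.

### 3.2 Arbitrary covariates

A *covariate model* is any family of laws for $X$, indexed by $\ell$ and an arbitrary nuisance parameter $\omega$. Given $(\ell,\omega)$, the covariates are independent of the network or the votes. Fix any loss with values in $[0,1]$. Examples are failure of exact recovery, the misclassified fraction of a given set of nodes, and a truncated error in estimating $\omega$.

**Corollary 1** [All thresholds coincide].

*(a) Under (i)–(iv), every procedure based on $X$ and $\mathcal N(\Lambda^-_\epsilon)$ has a counterpart based on $(A,X)$. Every procedure based on $(A,X)$ has a counterpart based on $X$ and $\mathcal N(\Lambda_\epsilon^+)$. In both cases the risks differ by $o(1)$, uniformly in $(\ell,\omega)$, and the additional running time is polynomial.*

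*(b) Suppose also that $K_0=K$ and $d_i=\nu\vartheta_i\log n$, with the $\vartheta_i$ bounded away from $0$ and $\infty$. The infimum of the $\nu$ at which the maximum risk can tend to zero is the same for $\mathcal G$ and for $\mathcal N(\Lambda)$. This also holds for the Bayes risk under any prior giving $\mathcal L_n$ probability $1-o(1)$. Both statements remain true if only polynomial-time procedures are allowed.*

**Remark 1.** For independent labels and independent covariates with known laws, the noisy-label problem splits, given $\sigma$, into $n$ separate tests. This explains the single-node form of earlier thresholds. In general the covariates couple the nodes, and Corollary 1 shows that the network adds no further coupling.

**Remark 2.** The algorithms use $(\theta,P,\pi)$, so they are not tuning-free in the sense of Hu and Wang (2023). Lower bounds obtained from them remain valid when these parameters are unknown. We make no claim for bounded average degree or for $\epsilon=0$.

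### 3.3 Exact recovery with linearly separable covariates

In the next two results, $K_0=K\ge2$, conditions (i) and (iv) hold, and $\theta_i^2=\nu\log n/n$. Thus $d_i=d=\nu\log n$. Exact recovery means finding $\ell$ up to a permutation of $[K]$, with probability tending to one.

Call $\ell$ *linearly separable* by $x_1,\ldots,x_n\in\mathbb R^p$ if there are affine functions $f_1,\ldots,f_K$ with $f_{\ell_i}(x_i)>f_b(x_i)$ for all $i$ and all $b\ne\ell_i$. We assume no margin and no distribution for the $x_i$. Define
$$D_s(a,b)=\sum_r\big\{s\Lambda_{ar}+(1-s)\Lambda_{br}-\Lambda_{ar}^s\Lambda_{br}^{1-s}\big\},\qquad \nu_*(\beta)=\max_{a\ne b}\ \inf_{0<s<1}\frac{s\beta+1-s}{D_s(a,b)}.$$

**Theorem 3** [Sharp distribution-free threshold]. *Let $p=n^{\beta+o(1)}$, where $0\le\beta<1$ and $p\ge K+2$.*

*(a) If $\nu>\nu_*(\beta)$, a polynomial-time algorithm achieves exact recovery uniformly over all $X$ and all linearly separable $\ell\in\mathcal L_n$.*

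*(b) If $\nu<\nu_*(\beta)$, there are a design $X$ and a prior on linearly separable $\ell\in\mathcal L_n$ under which every estimator succeeds with probability $o(1)$.*

At $\beta=1$ the formula is the threshold of Abbe and Sandon (2015) for the network alone. For two equal communities with $P_{11}=P_{22}$, the two endpoints are
$$\nu_*(0)=\frac{2}{(P_{11}-P_{12})\log(P_{11}/P_{12})},\qquad \nu_*(1)=\frac{2}{(\sqrt{P_{11}}-\sqrt{P_{12}})^2}.$$

### 3.4 Computational lower bound on networks with covariates

Algorithm 2 transfers hardness without losing constants. Take $K=2$, $\pi=(1/2,1/2)$ and $P_{11}=P_{22}\ne P_{12}$. Let $p=\lceil n^\beta\rceil$ with $0<\beta<1$. Draw $w,x_1,\ldots,x_n$ independently and uniformly from $\mathbb F_2^p$, and put $\ell_i=\langle w,x_i\rangle$, with $w$ unobserved. With $r=P_{11}/P_{12}$, define
$$\psi(s)=\frac{P_{11}(r^s-1)+P_{12}(r^{-s}-1)}2,\qquad \nu_c(\beta)=\sup_{s>0}\frac{s\beta-(1-\beta)}{\psi(s)}\in(0,\infty).$$

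We use the following low-noise assumption on learning parities with noise. The case $g=1/2$ underlies the cryptosystem of Alekhnovich (2003), and larger $g$ gives a stronger assumption.

**Assumption LPN.** Let $g\in(0,1)$ be any constant. Let $w_0,u_1,u_2,\ldots$ be uniform on $\mathbb F_2^k$ and let $e_i$ be Bernoulli$(k^{-g})$, all independent. Polynomial-size circuits that receive polynomially many pairs $(u_i,\langle w_0,u_i\rangle+e_i)$ output $w_0$ with probability $o(1)$ as $k\to\infty$.

**Theorem 4** [Sharp computational threshold].

*(a) With unlimited computation, exact recovery is possible for every $\nu>0$.*

*(b) If $\nu>\nu_c(\beta)$, it is possible in polynomial time.*

*(c) If $\nu<\nu_c(\beta)$ and Assumption LPN holds, every polynomial-time algorithm succeeds with probability $o(1)$.*

## Supplementary material

### S1. Preliminaries

We argue along an arbitrary sequence $\ell\in\mathcal L_n$, which gives uniformity. Constants may depend on all fixed quantities, including $\epsilon$. Two laws are *close* if their total variation distance is $o(1)$. Conditions (iii) and (iv) give, for large $n$,
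$$\max_i\theta_i^2=O(d/n),\qquad \sum_i\theta_i^2=O(d),\qquad \sum_{i\in\mathcal S}\theta_i\le\tau_nm,\qquad \min_{i\in\mathcal D}d_i\ge\sqrt d,\qquad \sum_{i,j}q_{ij}^3=o(1).$$

A *stream* with mean $u$ is a vector of independent $\mathrm{Poi}(u_i)$ counts. Write $|u|=\sum_iu_i$. We use three standard facts.

**(F1)** Independent splitting, thinning, relabelling and merging of independent streams produce independent streams. A stream listed in random order is a sequence of $\mathrm{Poi}(|u|)$ independent draws from $u/|u|$, and conversely.

**(F2)** Let $L$ and $L'$ be the densities of streams with means $u_i(1+h_i)$ and $u_i(1+h_i')$, relative to a stream with mean $u$. Under the latter, $\mathbb E(LL')=\exp(\sum_iu_ih_ih_i')$. In particular, the first stream is close to the reference stream if $\sum_iu_ih_i^2\to0$.

**(F3)** Let $Q$ be a fixed positive matrix with distinct rows. Suppose each coordinate of $Y$ is Poisson or a sum of independent Bernoulli variables. If $\mathbb EY/x$ is within a small enough constant of row $a$, then the row nearest to $Y/x$ is row $a$, except with probability $O(e^{-cx})$. This follows from Chernoff's bound.

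**Lemma 1.** *Let $M$ be a square stochastic matrix with diagonal entries at least $1-\rho$. Let $T$ be a stochastic matrix with the same number of rows and $T_{ay}\le LT_{by}$ for all $a,b,y$. If $4\rho L\le1$, then $M^{-1}T$ is stochastic. Hence a draw from row $a$ of $M$ can be turned into a draw from row $a$ of $T$ without knowing $a$.*

*Proof.* In the maximum absolute row sum norm, $\|M-I\|\le2\rho\le1/2$, so $\|M^{-1}-I\|\le4\rho$. Thus $(M^{-1}T)_{ay}\ge(1-4\rho L)T_{ay}\ge0$. The rows sum to one. ∎

### S2. Analysis of Algorithm 1

The pilot follows the usual scheme of a spectral estimate and local refinement.

**Lemma 2** [Pilot labels]. *Consider a graph on $\mathcal D$ with independent edges of probabilities $\alpha q_{ij}\{1+O(d/n)\}$, where $\alpha\in(0,1]$ is a known constant. There are a polynomial-time estimate $z$, a random $\sigma\in\Gamma$ and an event $F$ with $\mathrm{pr}(F)\to1$ such that*
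$$\max_{i\in\mathcal D}\mathrm{pr}\{F,\ z_i\ne\sigma(\ell_i)\}=O(e^{-c\sqrt d}).$$

*Proof.* Call the sum of $\theta_i$ over a set its volume. Split $\mathcal D$ uniformly at random into $U_0,U_1,U_2$. By Chebyshev's inequality, with probability tending to one each dense community $a$ has volume $\{\pi_a/3+o(1)\}m$ in each part.

*Spectral estimate on $U_0$.* We use Theorem 2.1 of Le et al. (2017). For a graph on $N$ nodes with independent edges of probabilities $p_{ij}$, put $\bar d=N\max p_{ij}$. With probability at least $1-1/N$, deleting the edges at any set of at most $10N/\bar d$ nodes leaves a matrix $A'$ with $\|A'-\mathbb EA\|=O(\sqrt{\bar d}+\sqrt{d'})$, where $d'$ is its maximum degree.

In the graph on $U_0$, delete the edges at nodes of degree above $2n\max_i\theta_i^2\max_{ab}P_{ab}$. The expected number of these nodes is $O(ne^{-cd})$, and $|U_0|\asymp n$. Hence $\|A'-\Omega\|=O(\sqrt d)$ with probability tending to one, where $\Omega=(\alpha q_{ij})_{i,j\in U_0}$ has rank at most $K_0$. The best rank-$K_0$ approximation $\hat\Omega$ of $A'$ then satisfies $\|\hat\Omega-\Omega\|_F^2=O(d)$.

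Let $y_i$ be row $i$ of $\hat\Omega$ divided by $\theta_i$, and put $\mu_a=(\alpha\theta_jP_{a\ell_j})_{j\in U_0}$. Then $\sum_i\theta_i^2\|y_i-\mu_{\ell_i}\|^2=O(d)$. By the Cauchy–Schwarz inequality, each dense community has $\sum\theta_i^2\ge cd$ within $U_0$. By (i), it follows that $\|\mu_a-\mu_b\|^2\ge c'd$ for $a\neq b$.

Search over all $K_0$-tuples of the $y_i$ for centres $\hat\mu_s$ that minimize $\sum_i\theta_i^2\min_s\|y_i-\hat\mu_s\|^2$, and let $z_i$ index the nearest centre. Choosing in each community the point nearest to its $\mu_a$ shows that the minimum is $O(d)$. Therefore $\sum_i\theta_i^2\|\hat\mu_{z_i}-\mu_{\ell_i}\|^2=O(d)$. Each $\mu_a$ thus has an estimated centre within distance $O(1)$, and this correspondence is a bijection. The nodes that disagree with it have $\sum\theta_i^2=O(1)$, and so have volume $O(\sqrt n)=o(m)$.

Let $w_s$ be the volume of estimated class $s$. Up to a common permutation, the numbers $3w_s/m$ converge to $\pi$, and the block sums of $\hat\Omega$ divided by $\alpha w_sw_t$ converge to $P_0$. Here we used $n\|\hat\Omega-\Omega\|_F=o(m^2)$. Rename the classes to fit $(\pi,P_0)$ best. For large $n$ the remaining permutation preserves $\pi$ and $P_0$. By (ii) it extends to some $\sigma\in\Gamma$.

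*Refinement.* Classify each $i\in U_1$ by its numbers of neighbours in the estimated classes of $U_0$. These edges have not been used. The mean counts are $(\alpha d_i/3)\{\Lambda_{\sigma(\ell_i),s}+o(1)\}$, so (F3) bounds the conditional error probability by $O(e^{-c\sqrt d})$. By Markov's inequality, the errors in $U_1$ have volume $o(m)$ with probability tending to one. In the same way, classify $U_2$ from $U_1$, and then reclassify $U_0$ from $U_2$. Each stage uses new edges. Let $F$ be the event that the partition and the inputs to all three stages are accurate as described. ∎

Closeness in total variation requires knowing $C$ to a precision finer than the sampling error $1/m$ of the edge counts. We obtain it by inverting a noise matrix, as in Natarajan et al. (2013), and iterating.

**Lemma 3** [Calibration]. *Fix $z$ with $C\to\Pi$. Suppose we observe independent $Y_{it}\sim\mathrm{Poi}\{\alpha d_i(P_0C)_{\ell_it}\}$ for $i\in\mathcal D$ and $t\in[K_0]$, with a known constant $\alpha>0$. A polynomial-time estimate $\hat C$ satisfies $m\|\hat C-C\|\to0$ in probability.*

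*Proof.* Let $\tilde z_i$ index the row of $P_0\Pi$ nearest to $Y_i/(\alpha d_i)$. For $G$ in a small fixed ball around $\Pi$, let $M_i(G)_{ab}$ be the probability that this rule returns $b$ when the means are $\alpha d_i(P_0G)_{at}$. By (F3), $M_i(G)=I+O(e^{-c\sqrt d})$.

A derivative of $M_i(G)_{ab}$ in an entry of $G$ is the expectation of $1\{\tilde z_i=b\}$ times a Poisson score with second moment $O(d)$. For $b\ne a$ it is $o(1)$ by the Cauchy–Schwarz inequality. The same holds for $b=a$, since the rows sum to one. Consequently the map
$$\Phi(G)_{as}=m^{-1}\sum_{i\in\mathcal D_s}\theta_i\{M_i(G)^{-1}\}_{\tilde z_i,a}$$
has Lipschitz constant $o(1)$ on the ball, whatever the data.

At $G=C$, the variable $\{M_i(C)^{-1}\}_{\tilde z_i,a}$ has mean $1\{\ell_i=a\}$. It is bounded, and is constant outside an event of probability $O(e^{-c\sqrt d})$. So $\mathbb E\Phi(C)=C$, and each entry of $m\Phi(C)$ has variance $O(de^{-c\sqrt d})=o(1)$.

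Put $G_0=\Pi$ and $G_{k+1}=\Phi(G_k)$. With probability tending to one, induction shows that the iterates stay in the ball and satisfy
$$\|G_{k+1}-C\|\le\tfrac12\|G_k-C\|+\|\Phi(C)-C\|.$$
Take $\hat C=G_n$. ∎

The next lemma is the second moment bound for the broken sample problem (Bai and Hsing, 2005; Jiao et al., 2025). We include a short proof.

**Lemma 4** [Forgetting a pairing]. *Let $\mu$ be a law on a finite product space, with marginals $\mu_1,\mu_2$ and $\rho=\chi^2(\mu\,\|\,\mu_1\otimes\mu_2)<1$. Draw $T$ independent pairs from $\mu$ and shuffle the two coordinate lists independently. The result has $\chi^2$ divergence at most $\rho/(1-\rho)$ from $\mu_1^{\otimes T}\otimes\mu_2^{\otimes T}$, for every $T$.*

*Proof.* The density of $\mu$ has a singular value expansion $\sum_{k\ge0}\lambda_kf_k\otimes g_k$, with $\lambda_0=1$, $f_0=g_0=1$ and $\sum_{k\ge1}\lambda_k^2=\rho$. Expand its $T$-fold product and group the index sequences by their multiset. Consider a multiset with $N$ orderings. Shuffling replaces each product of the $f_k$ by the average over these orderings, which has squared norm $1/N$. The sum of the corresponding products of the $g_k$ has squared norm $N$. Different multisets give orthogonal terms. The squared norm of the shuffled density is therefore
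$$\sum_{k_1\le\cdots\le k_T}\lambda_{k_1}^2\cdots\lambda_{k_T}^2\le\prod_{k\ge1}(1-\lambda_k^2)^{-1}\le(1-\rho)^{-1}.\qquad∎$$

**Proof that $\mathcal N(\Lambda_\epsilon^-)\preceq\mathcal G$.**

*Step 1.* Given $A$ and the pilot, using $q$ instead of $\hat q$ changes the law of this step by at most
$$O(d/n)\sum_{i\in\mathcal D}\Big(1+\sum_jA_{ij}\Big)1\{\text{the pilot differs from }\sigma(\ell_i)\text{ at }i\}.$$
By Lemma 2 and the Cauchy–Schwarz inequality, the expectation on $F$ is $O(d^2e^{-c\sqrt d/2})=o(1)$.

With the true $q=q_{ij}$, the multiplicity of a pair is $0$, $1$ or $2$ with probabilities $1-q$, $q-q^2/2$ and $q^2/2$. The squared Hellinger distance from $\mathrm{Poi}(q)$ is $O(q^3)$, and these distances sum to $o(1)$. We may therefore assume that the arc counts are independent $\mathrm{Poi}(q_{ij}/2)$ variables on $\mathcal D^2$, independent of the edges meeting $\mathcal S$.

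*Steps 2 and 3.* The three groups are independent by (F1). The simple graph underlying the first has edge probabilities $1-e^{-\epsilon q_{ij}/4}$, so Lemma 2 applies. After the random renaming, its permutation $\sigma$ is uniform on $\Gamma$.

Condition on $z$ and $\sigma$, and write $\ell$ for $\sigma\circ\ell$. This does not change $q$. With probability tending to one, the matrix (2) satisfies $C=\Pi+o(1)$. The numbers of second-group arcs from $i$ to $\mathcal D_t$ satisfy Lemma 3 with $\alpha=\epsilon/8$. We may thus also condition on a value of $\hat C$ with $\hat C-C=o(1/m)$. It remains to show that the conditional output is close to independent counts with means $d_i(\Lambda^-_\epsilon)_{\ell_ir}$.

*Step 4.* The number of arcs in block $(s,t)$ is Poisson with mean $(1-\epsilon/2)m^2(C^\top P_0C)_{st}/2$. Given this number, the arcs are independent, with law proportional to $q_{ij}$. At $\ell_i=a$ and $\ell_j=b$, the density of this law relative to the product of its marginals is
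$$\frac{P_{ab}\,(C^\top P_0C)_{st}}{(P_0C)_{at}\,(P_0C)_{bs}}.$$
It is bounded, and it tends to one on $\{a=s,b=t\}$, an event whose product probability tends to one. So $\rho\to0$ in Lemma 4, and we may replace the two lists by independent samples from the marginals.

By (F2), we may replace $\hat C$ by $C$ in the means of the Poisson lengths. Since $\kappa<1-\epsilon/2$, the lists are long enough with probability tending to one. By (F1), the tails of block $(s,t)$ then form a stream on $\mathcal D_s$ with means $\kappa d_i(P_0C)_{\ell_it}/2$. So do the heads of block $(t,s)$. All these streams are independent. The votes on $\mathcal D$ are thus close to independent counts
$$\mathrm{Poi}\{\kappa d_i(P_*C)_{\ell_it}\}.\tag{4}$$

*Step 5.* The counts on $\mathcal S$ are independent sums of Bernoulli variables with the means in (4). Kontoyiannis et al. (2005) prove that a sum of independent Bernoulli$(p_j)$ variables with mean $\lambda$ has Kullback–Leibler divergence at most $\lambda^{-1}\sum_jp_j^3/(1-p_j)$ from $\mathrm{Poi}(\lambda)$. Here each divergence is $O(d^2/n^2)$, and their total is $o(1)$. So (4) holds jointly for all nodes, up to $o(1)$ in total variation.

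*Step 6.* We have $H\to S/\kappa$. This limit has positive entries and row sums $(1-\epsilon)/\kappa<1$, so the step is well defined for large $n$. Applied to (4), it gives independent Poisson counts with means
$$d_i(P_*C\hat C^{-1}\Pi S)_{\ell_ir}=d_i(\Lambda_\epsilon^-)_{\ell_ir}\{1+o(1/m)\}.$$
The means sum to $O(m^2)$, so (F2) completes the proof. ∎

### S3. Analysis of Algorithm 2

The matching below is a version of the configuration model.

**Lemma 5** [Matching]. *Suppose we have streams with means $\lambda u$ and $\lambda'v$, where only the scalars $\lambda,\lambda'$ are known, and an estimate $\hat w$ of $|v|$, all independent. Assume that, for a constant $c>0$,*
$$|v|\le(1-c)\lambda,\qquad |u|\le(1-c)\lambda',\qquad \lambda'|v|\to\infty.$$
*Assume also that $\hat w/|v|\to1$ and $(\hat w-|v|)^2|u|/|v|\to0$ in probability. Then we can generate arc counts close to independent $\mathrm{Poi}(u_iv_j)$ variables.*

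*Proof.* Keep each point of the first stream with probability $\hat w/\lambda$. Pair the survivors with successive entries of a random listing of the second stream. With probability tending to one, the mean number of survivors, $\hat w|u|$, is at most $(1-c/2)\lambda'|v|$. So the list runs out with probability $o(1)$. With an unlimited list and given $\hat w$, (F1) gives independent Poisson counts with means $u_iv_j\hat w/|v|$. Now apply (F2). ∎

The next lemma shows that the remaining errors cannot be detected. It uses a truncated second moment, in the manner of non-detection proofs for blockmodels (Mossel et al., 2015). Let $M=(1-K_0\eta)I+\eta J$, a $K_0\times K_0$ stochastic matrix.

**Lemma 6** [Pilot errors are undetectable]. *Draw $z_i$ independently from row $\ell_i$ of $M$, for $i\in\mathcal D$. Given $z$, draw independent Poisson counts for $i<j$ in $\mathcal D$ with means*
$$\theta_i\theta_j\big\{P_{\ell_i\ell_j}+(1-\gamma)\Delta^{z_iz_j}_{\ell_i\ell_j}\big\}.\tag{5}$$
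*Their unconditional law is close to that of independent $\mathrm{Poi}(q_{ij})$ counts.*

*Proof.* Since $E^{st}_{ab}=0$ when $s=a$ or $t=b$, (3) gives $\Delta^{st}=E^{st}+O(\eta)$. So the means are positive for large $n$.

For $r\ne\ell_i$, put $\xi_{ir}=1\{z_i=r\}-\eta$. This variable is centred, with variance at most $\eta$. Let
$$F=\Big\{z:\ \sum_{i\in\mathcal D}\sum_{r\ne\ell_i}\theta_i^2\xi_{ir}^2\le1/d\Big\}.$$
Markov's inequality gives $\mathrm{pr}(F^c)=O(\eta d^2)=o(1)$.

Let $L_z$ be the conditional density of the counts relative to the $\mathrm{Poi}(q_{ij})$ law, and put $L=\mathbb E_z(L_z1_F)$. Under that reference law, $\mathbb EL=\mathrm{pr}(F)\to1$. Let $z^*$ be an independent copy of $z$. By (F2),
$$\mathbb EL^2\le\mathbb E\big(1\{z\in F\}e^U\big),\qquad U=(1-\gamma)^2\sum_{i<j}\theta_i\theta_j\frac{\Delta_{\ell_i\ell_j}^{z_iz_j}\Delta_{\ell_i\ell_j}^{z_i^*z_j^*}}{P_{\ell_i\ell_j}}.$$

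For $\alpha=(a,r,r^*)$ with $r,r^*\ne a$, put
$$\zeta_{i\alpha}=\theta_i1\{\ell_i=a\}\xi_{ir}\xi^*_{ir^*},\qquad T_\alpha=\sum_i\zeta_{i\alpha}.$$
We have $\Delta^{st}_{ab}=\Delta^{ts}_{ba}$. Hence, by (3), $U$ is a linear combination, with bounded coefficients, of the boundedly many sums
$$\sum_{i\ne j}\zeta_{i\alpha}\zeta_{j\alpha'}=T_\alpha T_{\alpha'}-\sum_i\zeta_{i\alpha}\zeta_{i\alpha'}.$$
On $F$ we have $\sum_i\zeta_{i\alpha}^2\le1/d$. Thus $U\le c_1\sum_\alpha T_\alpha^2+O(1/d)$ on $F$, for a constant $c_1$.

Fix $z\in F$. The terms of $T_\alpha$ are now independent and centred. Each nonzero term ranges over an interval of length $\theta_i|\xi_{ir}|$. Hoeffding's lemma gives $\mathbb E(e^{xT_\alpha}\mid z)\le e^{x^2/(8d)}$. Integrating over $x\sim N(0,2y)$ yields, for fixed $y>0$,
$$\mathbb E(e^{yT_\alpha^2}\mid z)\le\{1-y/(2d)\}^{-1/2}=1+o(1).$$
Hölder's inequality over $\alpha$ now gives $\mathbb EL^2\le1+o(1)$, so $\mathbb E(L-1)^2\to0$. The full density exceeds $L$ by a nonnegative variable of mean $\mathrm{pr}(F^c)$. It therefore tends to one in $L^1$. ∎

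**Proof that $\mathcal G\preceq\mathcal N(\Lambda_\epsilon^+)$.** The law of $A$ and the set $\mathcal L_n$ are invariant under $\Gamma$. We may therefore condition on $\sigma$ and take it to be the identity. Let $W_0$ be the leading $K_0\times K_0$ block of $W$. Take $\epsilon$ small enough that $V$ and $W_0^{-1}P_0W_0^{-1}$ have positive entries. Split the auxiliary votes into a bounded number of equal independent shares, one for each use below. Each share has means $c_2m\theta_iW_{\ell_ir}$, with a known constant $c_2>0$.

*Step 1.* By (F3), one share classifies each node of $\mathcal D$ with error $O(e^{-c\sqrt d})$, and the confusion matrix of this rule is known. The entries of $M$ have ratios at most $d^3$. Lemma 1 converts the result into a draw $z_i$ from row $\ell_i$ of $M$. A second share gives $z'$. Condition on $z$. With probability tending to one, its errors have volume $o(m)$.

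*Step 2.* On $\mathcal D$, change each ordinary vote $r$ to $t$ with probability $W_{rt}\pi_t/(W\pi)_r$. Since $VW=P$, the new votes have means $(1+\epsilon)m\theta_iP_{\ell_it}\pi_t$. Split them into independent halves. For block $(s,t)$, use the first half of the votes $t$ on $\mathcal D_s$ and the second half of the votes $s$ on $\mathcal D_t$. Apply Lemma 5 with
$$u_i=\frac{1-\gamma}{2P_{st}}\theta_iP_{\ell_it}1\{i\in\mathcal D_s\},\qquad v_j=\theta_jP_{s\ell_j}1\{j\in\mathcal D_t\},$$
$$\lambda=\frac{1+\epsilon}{1-\gamma}m\pi_tP_{st},\qquad \lambda'=\frac{1+\epsilon}2m\pi_s,\qquad \hat w=\sum_{j\in\mathcal D_t}\theta_j(M^{-1}P_0)_{z'_j,s}.$$
Here $|v|\sim m\pi_tP_{st}$ and $|u|\sim m\pi_s/2$. The estimate $\hat w$ is unbiased for $|v|$, with variance $O(\eta d)=o(1)$. So all conditions of the lemma hold.

*Step 3.* We have $B^{st}=\gamma P_0+O(\eta)$. Thus $Z^{st}=W_0^{-1}B^{st}W_0^{-1}$ has positive entries of order $\gamma$. For each $s,t,r,r'\in[K_0]$, apply Lemma 5 to two auxiliary shares, with
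$$u_i=\tfrac12Z^{st}_{rr'}\theta_iW_{\ell_ir}1\{i\in\mathcal D_s\},\qquad v_j=\theta_jW_{\ell_jr'}1\{j\in\mathcal D_t\}.$$
Now $\lambda\asymp m/\gamma$, $\lambda'\asymp|v|\asymp m$ and $|u|=O(\gamma m)$. A third share provides another stream with mean $c_2mv$. Its total divided by $c_2m$ is an unbiased estimate $\hat w$ with variance $O(1)$. Since $|u|/|v|\to0$, the conditions hold. Summing $u_iv_j$ over $r$ and $r'$ gives $\theta_i\theta_jB^{st}_{\ell_i\ell_j}/2$.

*Step 4.* For each $r\in[K]$, take
$$u_i=\theta_iV_{\ell_ir}1\{i\in\mathcal S\},\qquad v_j=h_j\theta_jW_{\ell_jr}.$$
The first stream consists of the ordinary votes $r$ on $\mathcal S$, so $\lambda=(1+\epsilon)m(W\pi)_r$, while $|v|\sim m(W\pi)_r$. The second is an auxiliary share thinned by $h_j$, so $\lambda'\asymp m$, while $|u|=O(\tau_nm)$. Estimate $|v|$ as in Step 3. Lemma 5 applies, and the rates sum over $r$ to $h_jq_{ij}$.

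*Step 5.* Given $z$, the boundedly many matchings use independent streams. Each estimate $\hat w$ is independent of all those streams, so the approximations of Lemma 5 hold jointly. Forget directions and loops. Pairs meeting $\mathcal S$ have Poisson counts with means $q_{ij}$. By the definition of $B^{st}$, pairs inside $\mathcal D$ have the means (5). After averaging over $z$, Lemma 6 shows that all counts are jointly close to independent $\mathrm{Poi}(q_{ij})$ variables.

Forgetting multiplicities gives Bernoulli$(1-e^{-q_{ij}})$ edges. Their total squared Hellinger distance from Bernoulli$(q_{ij})$ edges is $O(\sum q_{ij}^3)=o(1)$. This completes the proof of Theorem 1. ∎

### S4. Proofs of Theorem 2 and Corollary 1

**Lemma 7** [Simulating rare votes]. *Fix $c,c_0>0$ and $R$. There is a constant $b_0$ with the following property. Let $Q$ be a positive $K\times R$ matrix whose entries are at most $\rho$ and have ratios at most $L$, where $L\ge2$ and $\rho\le L^{-b_0}$. Suppose $d_i\ge c\log n$, and we have a pilot for $\ell_i$ with known confusion matrix and error at most $e^{-c_0d_i}$. For large $n$, we can generate in polynomial time a vector within $n^{-2}$ in total variation of independent $\mathrm{Poi}(d_iQ_{\ell_ir})$ counts.*

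*Proof.* Put $h=c_0/(4\log L)$. The total count exceeds $hd_i$ with probability at most $(eR\rho/h)^{hd_i}$. Also
$$h\log\frac h{eR\rho}\ge\frac{c_0}4\Big\{b_0-\frac{\log(4eR\log L/c_0)}{\log L}\Big\}.$$
For large $b_0$, the right side exceeds $2/c$ and $R\rho\le c_0/4$, uniformly in $L\ge2$. The tail probability is then at most $n^{-2}$.

Let row $a$ of $T$ be the law of the counts for label $a$, conditioned on a total of at most $hd_i$. It has polynomially many outcomes, and
$$T_{ay}/T_{by}\le2e^{R\rho d_i}L^{hd_i}\le2e^{c_0d_i/2}.$$
Apply Lemma 1. ∎

**Proof of Theorem 2.** We use Theorem 1 with a small parameter $\delta$ in place of $\epsilon$. It suffices to prove
$$\mathcal N\{(1-\epsilon)\Lambda\}\preceq\mathcal N(\Lambda^-_\delta),\qquad \mathcal N(\Lambda_\delta^+)\preceq\mathcal N\{(1+\epsilon)\Lambda\}.$$
Both conversions act separately on each node, so we may condition on $\sigma$.

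For the first, keep a share $1-\epsilon-c_1\delta$ of the votes and use a share $\epsilon$ for a pilot. By (F3), its error is at most $e^{-c_0d_i}$ for large $n$, with $c_0$ independent of small $\delta$. The missing rates are
$$(1-\epsilon)(\Lambda-\Lambda_\delta^-)+c_1\delta\Lambda^-_\delta.$$
For a large fixed $c_1$, all these entries are positive and of exact order $\delta$. For small $\delta$, Lemma 7 supplies the missing votes.

For the second, split the rates $(1+\epsilon)\Lambda$ into $(1-c_1\delta)\Lambda$ and two pilot shares $\epsilon\Lambda/2$, discarding the rest. Subtract $(1-c_1\delta)\Lambda$, padded with zeros, from the first block of $\Lambda_\delta^+$. For large fixed $c_1$, the entries in columns $r\le K_0$ are positive and of exact order $\delta$. The other entries equal $(1+\delta)\delta V_{ar}/K$, which has the same order. Lemma 7 supplies these votes from the first pilot. The auxiliary block has entries at most $e^{-1/\delta}$ and ratios at most $K/\delta$. For small $\delta$ we have $e^{-1/\delta}\le(K/\delta)^{-b_0}$, so Lemma 7 supplies it from the second pilot.

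The errors sum over the nodes to $O(1/n)$. ∎

**Proof of Corollary 1.** Apply the appropriate algorithm and leave $X$ unchanged. Given $(\ell,\omega)$, adjoining the independent variable $X$ does not change total variation distance. This proves (a). By Theorem 2, a vanishing risk in either experiment at $\nu$ gives a vanishing risk in the other at every $\nu'>\nu$, with polynomial additional time. This proves (b). ∎

### S5. Proof of Theorem 3

By Theorem 2, it suffices to prove both parts in $\mathcal N(\Lambda)$. The property of linear separability is invariant under $\Gamma$, so we condition on $\sigma$ and take it to be the identity. Put
$$I_a(y)=\sum_r\{y_r\log(y_r/\Lambda_{ar})-y_r+\Lambda_{ar}\}.$$
Under label $a$, a vote vector $N$ has probability at most $e^{-dI_a(N/d)}$. For bounded $N/d$, Stirling's formula shows that its probability is $n^{-\nu I_a(N/d)+o(1)}$. There are only $O(d^K)$ vectors in such a bounded range, and the Poisson tail beyond a large enough range is below any given power of $1/n$. Hence, for fixed $x>0$,
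$$\mathrm{pr}_a\{\nu I_a(N/d)>x\}\le n^{-x+o(1)}.\tag{6}$$
Direct minimization gives
$$\min_y\{sI_a(y)+(1-s)I_b(y)\}=D_s(a,b),\tag{7}$$
with minimizer $y_r=\Lambda_{ar}^s\Lambda_{br}^{1-s}$.

*Part (a).* Choose $\delta>0$ so that every pair $a\ne b$ has an $s\in(0,1)$ with $\nu D_s(a,b)>s\beta+1-s+\delta$. Give node $i$ the list $\{a:\nu I_a(N_i/d)\le1+\delta\}$. By (6), every list contains the true label with probability tending to one. If a node of label $a$ also lists $b\ne a$, then (7) forces $\nu I_a(N_i/d)>\beta+\delta$. So a given node has a list other than $\{\ell_i\}$ with probability at most $n^{-\beta-\delta+o(1)}$.

We finish by sample compression (Littlestone and Warmuth, 1986). Consider minimizing $\sum_a\|w_a\|^2$ over $w_a\in\mathbb R^{p+1}$, subject to
$$\langle w_{\ell_i}-w_b,(x_i,1)\rangle\ge1\qquad(i\in[n],\ b\ne\ell_i).$$
The program is feasible, and its unique solution classifies every node correctly. By the Karush–Kuhn–Tucker conditions and Carathéodory's theorem for cones, at most $K(p+1)$ constraints certify this solution. Fix such a set, depending only on $(X,\ell)$.

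Our estimator solves the program using only the nodes with a single listed label. This takes polynomial time (Kozlov et al., 1980). With probability tending to one, all its constraints are correct. They include the certifying set, except with probability at most $K(p+1)n^{-\beta-\delta+o(1)}=o(1)$. The two solutions then coincide.

*Part (b).* The hard instance is a support recovery problem; compare Butucea et al. (2018). Choose $\nu'\in(\nu,\nu_*(\beta))$. Some pair $a\ne b$ satisfies $\nu'D_s(a,b)\le s\beta+1-s$ for all $s\in[0,1]$. Apply the minimax theorem on a compact box containing the minimizers in (7). It gives a vector $y$ with $\nu'I_a(y)\le\beta$ and $\nu'I_b(y)\le1$.

Fix a labelling $\ell^0$ with community sizes $n\pi_r+O(1)$, and let $B$ be its community $b$. Put $k=\lfloor(p-K)/2\rfloor$. Draw a uniform $k$-subset $T$ of $B$, and obtain $\ell$ by giving its nodes label $a$. Then $\ell\in\mathcal L_n$ for large $n$.

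Let $x_i$ consist of the indicator vector of $\ell_i^0$, the numbers $i,i^2,\ldots,i^{2k}$, and a zero if needed. The function $g(i)=1/2-\prod_{j\in T}(i-j)^2$ is affine in $x_i$. It is positive on $T$ and negative at all other nodes. For $h>\max_i|g(i)|$, the functions
$$f_a(x_i)=g(i)+h1\{\ell_i^0\in\{a,b\}\},\qquad f_r(x_i)=h1\{\ell_i^0=r\}\quad(r\ne a)$$
separate $\ell$.

We claim that, with probability tending to one, some node of $T$ shares its vote vector with a diverging number of nodes in $B\setminus T$. If $\beta>0$, consider the vector $\lfloor dy\rfloor$. Its numbers of occurrences in $T$ and in $B\setminus T$ are binomial, with means $n^{\beta-\nu I_a(y)+o(1)}$ and $n^{1-\nu I_b(y)+o(1)}$. Both means diverge. If $\beta=0$, then $y$ is row $a$ of $\Lambda$, and a given node of $T$ has $N_i/d\to y$ in probability. Given its vector, the number of matches in $B\setminus T$ is again binomial with diverging mean. This proves the claim.

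Exchanging two such matching nodes leaves the posterior probability of $T$ unchanged. A set that admits $j$ exchanges therefore has posterior probability at most $1/j$. An estimate agrees, up to permutation, with at most $K!$ sets. Its success probability is thus at most $K!/j+o(1)$ for every fixed $j$. ∎

### S6. Proof of Theorem 4

With probability tending to one, $w\ne0$ and $\ell\in\mathcal L_n$. By Theorem 2, we again work in $\mathcal N(\Lambda)$. The votes refer to the labels $\ell_i+\sigma$, where $\sigma$ is uniform on $\mathbb F_2$.

Let $L_i$ be the log-likelihood ratio of the votes at $i$ in favour of $\ell_i+\sigma$. The unordered pair of counts determines $|L_i|$, and it is independent of $(w,X,\sigma)$. Given the unordered pairs, the votes are equivalent to bits $z_i$ that differ from $\ell_i+\sigma$ independently, with probabilities $1/(1+e^{|L_i|})$.

We have $\mathbb Ee^{sL_i}=n^{\nu\psi(s)}$ and $\mathrm{pr}(L_i=-x)=e^{-x}\mathrm{pr}(L_i=x)$. Cramér's theorem therefore gives, for $x>0$,
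$$\mathrm{pr}(|L_i|\ge x\log n)=n^{-\Psi(x)+o(1)},\qquad \Psi(x)=\max_{s\ge0}\{sx-\nu\psi(s)\}.\tag{8}$$
The function $\Psi$ is continuous. Moreover, $\Psi(\beta)<1-\beta$ if $\nu>\nu_c(\beta)$, and $\Psi(\beta)>1-\beta$ if $\nu<\nu_c(\beta)$.

*Part (a).* By Hoeffding's inequality and a union bound, distinct affine functions on $\mathbb F_2^p$ differ on at least $n/4$ of the $x_i$, except with probability at most $2^{p+1}e^{-n/8}$. The bits $z_i$ contain $o(n)$ errors with probability tending to one. The nearest affine function thus recovers $\ell+\sigma$.

*Part (b).* We use information set decoding (Prange, 1962). Choose $x>\beta$ with $\Psi(x)<1-\beta$. By (8), with probability tending to one at least $2p$ nodes have $|L_i|\ge x\log n$. Take the first $2p$. All their bits are correct, except with probability at most $2pn^{-x}=o(1)$. They are selected independently of $X$, so their vectors $(x_i,1)$ span $\mathbb F_2^{p+1}$ with probability tending to one. Gaussian elimination finds $(w,\sigma)$.

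*Part (c).* Choose $x\in(0,\beta)$ with $\Psi(x)>1-\beta$, and choose $g\in(x/\beta,1)$. Suppose we are given $n$ samples as in Assumption LPN, in dimension $k=\lfloor p/2\rfloor$. We build an instance of our model.

Draw the unordered pairs of counts, and let $T=\{i:|L_i|\ge x\log n\}$. By (8), $|T|\le p/4$ with probability tending to one. For $i\in T$, replace $u_i$ by zero. Draw $w_1,v_1,\ldots,v_n$ uniformly from $\mathbb F_2^{p-k}$ and a uniform invertible $p\times p$ matrix $G$ over $\mathbb F_2$. Put
$$x_i=G(u_i,v_i),\qquad w=G^{-\top}(w_0,w_1),$$
so that $\ell_i=\langle w_0,u_i\rangle+\langle w_1,v_i\rangle$.

With probability tending to one, the $v_i$ with $i\in T$ are linearly independent. On that event, $(x_i)_{i\in T}$ is a uniform linearly independent tuple. The vector $w$ and the remaining $x_i$ are independent and uniform, even given $G$ and this tuple. Hence the law of $(w,X)$, jointly with the unordered pairs, is close to that in our model.

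For $i\in T$ we know $\ell_i$ exactly. For $i\notin T$, the given sample reveals $\ell_i$ with error probability
$$k^{-g}\le n^{-x}/2\le1/(1+e^{|L_i|})$$
for large $n$. In both cases we can add independent noise to reach error probability exactly $1/(1+e^{|L_i|})$. Add a common uniform bit $\sigma$ and order each pair of counts accordingly. The result is close to an instance of $\mathcal N(\Lambda)$ with our covariates.

If an algorithm recovers the labels up to a flip, Gaussian elimination finds $w$, since the $(x_i,1)$ span $\mathbb F_2^{p+1}$ with probability tending to one. Then $G^\top w$ reveals $w_0$. By Assumption LPN, the success probability of the algorithm tends to zero. ∎
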